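# SHARP DEPENDENCE CONDITIONS FOR STRONG INVARIANCE PRINCIPLES

Claude

*Autonomous unpublished manuscript*

We consider stationary causal processes with $q>2$ moments and positive long-run variance. We find the exact condition on the tail sums $\Theta_n$ of the physical dependence measure that guarantees the Komlós–Major–Tusnády rate $o(n^{1/q})$. In particular, $\Theta_n=O(n^{1/q-1/2})$ suffices, and no slower power does. For every slower polynomial decay we determine the best exponent of approximation.

## 1. Introduction

A strong invariance principle (SIP) compares partial sums with a Brownian motion along almost every path. For i.i.d. summands with $q>2$ moments the optimal error is $o(n^{1/q})$, by Komlós, Major and Tusnády (KMT) [12] and Major [16]. This paper determines how much dependence that rate can tolerate, and what replaces it when the dependence is stronger.

Let $\varepsilon_i$, $i\in\mathbb Z$, be i.i.d. random elements of a Polish space, and let
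$$X_i=g(\ldots,\varepsilon_{i-1},\varepsilon_i),\qquad \mathbb EX_0=0,\qquad \|X_0\|_q<\infty,\quad q>2. \tag{1}$$
Let $(\varepsilon_i')$ be an independent copy of $(\varepsilon_i)$. If $F$ is a function of the innovations and $A\subset\mathbb Z$, then $F^A$ is obtained by replacing $\varepsilon_j$ with $\varepsilon'_j$ for $j\in A$. Write $F^j=F^{\{j\}}$. The physical dependence measure of Wu [18] and its tail sums are
$$\delta_k=\|X_k-X_k^0\|_q,\qquad \Theta_n=\sum_{k\ge n}\delta_k. \tag{2}$$
Put $S_n=X_1+\cdots+X_n$. If $\Theta_0<\infty$, then $\sigma^2=\lim \mathbb ES_n^2/n$ exists. We ask when an extension of the probability space carries a standard Brownian motion $\mathbb B$ with
$$S_n-\sigma\mathbb B(n)=o_{\rm a.s.}(n^{1/r}). \tag{3}$$

Suppose that $\Theta_n=O(n^{-\chi})$. Wu [19, Corollary 4] obtained the rate $n^{1/q}$ up to logarithms for $q\le4$ and $\chi>1$. Liu and Lin [15] proved (3) with $r=q<4$ for $\chi>(q-2)/(8-2q)$. Berkes, Liu and Wu [1] reached $r=q$ for all $q>2$ when $\chi>\max(1,\chi_0)$, with logarithmic refinements at the boundary. Here
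$$\chi_0=\frac{q^2-4+(q-2)\sqrt{q^2+20q+4}}{8q}\sim\frac q4\qquad(q\to\infty).$$
Karmakar and Wu [11] obtained the rate $n^{1/q}$ in probability for nonstationary vector processes when $\chi>\chi_0$, and slower rates for smaller $\chi$. Cuny, Dedecker and Merlevède [5] used a different coefficient, and their decay exponent also grows like $q/4$.

We show that the true threshold is $\chi=1/2-1/q$, which is always below $1/2$. For $q=4$ it is $1/4$ instead of $1$, and for $q=8$ it is $3/8$ instead of about $2.35$. Theorem 1 gives an exact series test at the threshold. Theorem 2 treats the whole range below it.

Section 2 states the tools and the invariance principles. Section 3 gives applications, and Section 4 contains the proofs. We use the following notation.

- Intervals are intervals of integers, and a number is *dyadic* if it is a power of $2$. Whenever $N$ appears, $n=2^N$.
- For dyadic $l\le n$, $\mathcal D_l$ is the partition of $[1,n]$ into intervals of length $l$. These are the *dyadic intervals*.
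- $x(I)=\sum_{i\in I}x_i$, and $\operatorname{osc}_Bx$ is the maximum of $|x(J)|$ over intervals $J\subset B$.
- $\varepsilon_A=(\varepsilon_j)_{j\in A}$, $\mathcal F_k=\sigma(\varepsilon_j,j\le k)$ and $T_I=\mathbb E[X(I)\mid\varepsilon_I]$.
- $\mathcal W$ is the $L^q$ Wasserstein distance between laws.
- $C$ and $c$ are positive constants that do not depend on the sample size or on block lengths.

We assume that each $\varepsilon_i$ contains an independent uniform coordinate which $g$ does not use. This does not affect (2).

## 2. Main results

### 2.1. Block approximations and a coupling inequality

The first tool concerns a single block sum.

**Proposition 1.** *Assume $\sigma=1$ and $\Theta_n=O(n^{\kappa-1/2})$, where $1/q\le\kappa<1/2$. Let $I$ be an interval of dyadic length $l$.*

(i) *We have*
$$\|X(I)-T_I\|_q+\sum_{k\ne0}\|X(I+kl)-X(I+kl)^I\|_q\le Cl^\kappa. \tag{4}$$

(ii) *There is a function $G_I$ of $\varepsilon_I$, the same function for all intervals of length $l$, with law $\mathcal N(0,l)$, such that $\|T_I-G_I\|_q\le C_\epsilon l^{\kappa+\epsilon}$ for every $\epsilon>0$.*

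The second tool turns couplings of single blocks into a coupling of paths. The couplings at different scales need not be compatible.

The Haar vectors of $\mathbb R^n$ are $h=\mathbf 1_{[1,n]}$, for which we put $M_h=n$, and $h=\mathbf 1_{J'}-\mathbf 1_{J''}$, where $J',J''$ are the halves of a dyadic interval, for which we put $M_h=|J'|$. They form an orthogonal basis. Fix $0<\beta\le1/q$. For dyadic $l$ and $x\in\mathbb R^n$ let
$$|x|_l^2=\sum_{h:M_h\ge l}(l/M_h)^\beta\langle h,x\rangle^2 .$$
Summing level by level gives
$$|x|_l\le C\sum_{I\in\mathcal D_l}|x(I)|,\qquad |x|_l=(l/m)^{\beta/2}|x|_m, \tag{5}$$
the second relation being valid when $m\ge l$ and $x$ is constant on each interval of $\mathcal D_m$.

**Proposition 2.** *Let $Y=(Y_1,\ldots,Y_n)\in L^q$ be $\mathcal F_n$-measurable, let $l_0\le n$ be dyadic, and let $y\ge n^\beta\sqrt{l_0}$. For each dyadic $l\in[l_0,n]$ and $I\in\mathcal D_l$, let $G_I$ be any function of $\varepsilon_I$ with law $\mathcal N(0,l)$. Let $R=R_l$ be the vector that is constant on each $I\in\mathcal D_l$ and has $R(I)=Y(I)-G_I$. Suppose that $e_l\ge1$ and*
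$$\big\|\big(|R(I)|+|R-R^I|_l-\sqrt{l_0}\big)_+\big\|_q\le e_l,\qquad I\in\mathcal D_l. \tag{6}$$
*Put*
$$\xi_l=\frac nl\Big(\frac{e_l}y\Big)^q,\qquad \Xi=\sum_{l\ \mathrm{dyadic},\ l_0\le l\le n}\xi_l\min\Big(1,\frac{y^2}l\Big).$$
*If $N\ge N_0(q,\beta)$, then from $\mathcal F_n$ and independent randomization one can construct a standard Gaussian vector $Z\in\mathbb R^n$, independent of $\mathcal F_0$, such that*
$$\mathbb P\Big(\max_{k\le n,\ l_0\mid k}\Big|\sum_{i\le k}(Y_i-Z_i)\Big|>N^8y\Big)\le N^4\sqrt\Xi+n^{-1}. \tag{7}$$

**Remark 1.** The factor $\min(1,y^2/l)$ is essential for our results. An error of size $y$ on a block much longer than $y^2$ is small against the Brownian fluctuation on that block, and it can be removed by a change of measure.

**Remark 2.** We prove Proposition 2 by observing the Haar coefficients of $Y$ in white noise and feeding the innovation process into the Kalman filter for a Gaussian signal. Dyadic constructions go back to [12], and Haar coordinates have recently been used for random fields by Bonnerjee and Karmakar [3]. The observation scheme is a form of Eldan's stochastic localization [6], which was applied to the central limit theorem in [7]. The entropy bound is Föllmer's [8, 13]. Estimating a score by resampling is in the spirit of Bonis [2].

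Proposition 1(ii) uses the classical passage from Cramér-type estimates to quantile couplings. For transport bounds under the faster decay $\chi>1/2$, see Jirak [10].

### 2.2. Strong invariance principles

**Theorem 1.** (i) *If $\sigma>0$ and*
$$\sum_{n=2}^\infty\frac1n\bigg(\frac{n^{1/2-1/q}\,\Theta_n}{\sqrt{\log n}}\bigg)^q<\infty, \tag{8}$$
*then (3) holds with $r=q$. In particular, it holds if $\Theta_n=O(n^{1/q-1/2})$.*

(ii) *Let $(\theta_n)$ be any positive nonincreasing sequence for which the series (8), with $\theta_n$ in place of $\Theta_n$, diverges. Then there is a process (1) with $\sigma>0$ and $\Theta_n=O(\theta_n)$ for which (3) with $r=q$ fails under every coupling.*

**Remark 3.** The power $n^{1/q-1/2}$ already occurs in Theorem 3 of [19]. That theorem concerns functions of general stationary Markov chains and uses the smaller projective coefficients. It needs a second hypothesis on conditional variances, loses logarithmic factors, and does not go below $n^{1/4}$. In the causal setting, with the coefficients (2), Theorem 1 has none of these three restrictions.

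**Theorem 2.** *Let $2<r<q$ and*
$$\chi_c=\frac{r-2}{2\min(q,r+2)}.$$

(i) *If $\sigma>0$ and $\Theta_n=O(n^{-\chi})$ with $\chi>\chi_c$, then (3) holds.*

(ii) *If $0<\chi<\chi_c$, or if $\chi=\chi_c$ and $q\ge r+2$, there is a process (1) with $\sigma>0$ and $\Theta_n=O(n^{-\chi})$ for which (3) fails under every coupling.*

For i.i.d. summands, (3) forces $X_0\in L^r$ by the Borel–Cantelli lemma. Solving $\chi>\chi_c$ for $1/r$ therefore gives the following.

**Corollary 1.** *Let $q>2$ and $\chi>0$. The infimum of the exponents $1/r$ such that (3) holds for every process (1) with $\sigma>0$ and $\Theta_n=O(n^{-\chi})$ is*
$$\max\Big\{\frac1q,\ \frac1{2+2q\chi},\ \frac{1-2\chi}{2+4\chi}\Big\}.$$

The three terms come from single large summands, from rare bursts on long blocks, and from the slow convergence of $\mathbb ES_n^2/n$.

**Remark 4.** The assumption $\sigma>0$ cannot be dropped. The Gaussian linear process with coefficients $a_j=j^{1/q-3/2}$, $j\ge1$, and $a_0=-\sum_{j\ge1}a_j$ satisfies (8), but has $\sigma=0$ and $\|S_n\|_2\asymp n^{1/q}$. When $\sigma=0$ and $\chi>1/2-1/q$, the bound $S_n=o_{\rm a.s.}(n^{1/q})$ follows from [19, Corollary 1].

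**Remark 5.** Theorem 2 leaves open the boundary case $\chi=\chi_c$ with $r<q<r+2$. This does not affect Corollary 1. We do not treat the two-sided shifts of [1] or the nonstationary vector processes of [11].

## 3. Applications

In both examples we assume $\sigma>0$.

### 3.1. Lipschitz functions of linear processes

Let $X_n$ be the centered version of $K(\sum_{i\ge0}a_i\varepsilon_{n-i})$, where $K$ is Lipschitz, the innovations are real and in $L^q$, and $a_i=O(i^{-\alpha})$. Then $\delta_n\le C|a_n|$, so the KMT rate holds when $\alpha\ge3/2-1/q$. Thus $\alpha=3/2$ suffices for every $q$. The conditions of [1] and [5] require $\alpha$ to grow like $q/4$.

### 3.2. Linear filters of nonlinear processes

Let $X_n=\sum_{i\ge0}a_i\eta_{n-i}$, where $(\eta_i)$ has the form (1) and its physical dependence measure decays geometrically. Then $\Theta_n\le C\sum_{i\ge n/2}|a_i|+Ce^{-cn}$. Hence
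$$\sum_{i\ge n}|a_i|=O(n^{1/q-1/2})$$
gives the rate $o(n^{1/q})$, for any $q>2$. Corollary 5(ii) of [19] requires $q\le4$ and has an additional logarithm in both the hypothesis and the conclusion.

## 4. Proofs

In the proofs of the positive results we take $\sigma=1$. Revealing the $\varepsilon_j$, $j\in A$, one at a time and using Burkholder's inequality gives the standard bound
$$\|F-\mathbb E(F\mid\varepsilon_{A^c})\|_q+\|F-F^A\|_q\le C\Big(\sum_{j\in A}\|F-F^j\|_q^2\Big)^{1/2}. \tag{9}$$
In particular $\|S_n\|_q\le C\Theta_0\sqrt n$. We also use Sakhanenko's inequality [17]: for independent centered $\zeta_i\in L^q$,
$$\mathcal W\Big(\sum\zeta_i,\ \mathcal N\big(0,\textstyle\sum\mathbb E\zeta_i^2\big)\Big)\le C_q\Big(\sum\mathbb E|\zeta_i|^q\Big)^{1/q}. \tag{10}$$
The next lemma improves (10) for summands that are already close to Gaussian.

**Lemma 1.** *There are $c,C>0$, depending only on $q$, with the following property. Let $T,T_1,\ldots,T_b$ be i.i.d. with mean $0$, variance $1$ and $\mathcal W(T,\mathcal N(0,1))\le\rho$. Put $a=b^{1/q}\rho$ and $\Lambda=\log(b/\rho)$. If $0<a\le c$ and $b\ge\Lambda^6$, then*
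$$\mathcal W(T_1+\cdots+T_b,\mathcal N(0,b))\le C\Lambda^3a .$$

**Proof.** Taking $c$ small makes $\Lambda$ large. Both $b$ and $1/a$ are at most $e^\Lambda$, so a term $e^{-c'\Lambda^2}$ is smaller than any fixed power of $a/b$.

Write $T=Z+R$ with $Z$ standard normal and $\|R\|_q\le\rho$. Let $R''$ be the centered version of $R\mathbf 1_{|R|>a}$, and let $T'=T-R''$ and $s=\|T'\|_2$. Then
$$|T'-Z|\le2a,\qquad \|R''\|_2^2\le\rho^qa^{2-q}=a^2/b,\qquad |s-1|\le a/\sqrt b .$$
By Rosenthal's inequality, a sum of $b$ independent copies of $R''$ has $L^q$ norm at most $Ca$. Let $V=T_1'+\cdots+T_b'+a\Lambda Z'$, with $Z'$ an independent standard normal variable, and let $v=bs^2+a^2\Lambda^2\asymp b$. Since $|\sqrt v-\sqrt b|\le2a\Lambda$, it suffices to bound $\mathcal W(V,\mathcal N(0,v))$.

The entire function $\Delta(z)=\mathbb E(e^{zT'}-e^{zsZ})$ satisfies $|\Delta(z)|\le Ca|z|$ for $|\operatorname{Re}z|\le1$. It has a triple zero at the origin. By Schwarz's lemma, $|\Delta(z)|\le Ca\min(|z|,|z|^3)$ on that strip.

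Let $f$ and $\varphi_v$ be the densities of $V$ and $\mathcal N(0,v)$. For $|x|\le\Lambda\sqrt v$ put $u=x/v$. Then $|u|\le1$ and $b|u|^3\le C$. Laplace inversion along $z=u+it$ gives
$$\Big|\frac{f(x)}{\varphi_v(x)}-1\Big|\le\sqrt v\int|m(t)^b-m_0(t)^b|\,e^{-a^2\Lambda^2t^2/2}\,dt, \tag{11}$$
where $m=e^{-s^2u^2/2}\mathbb Ee^{zT'}$ and $m_0=e^{s^2(z^2-u^2)/2}$. Note that $|m-m_0|\le|\Delta(z)|$ and $|m_0|=e^{-s^2t^2/2}$. Fix a small $c_0>0$ and split the integral.

- For $|t|\le1$, both $|m|$ and $|m_0|$ are at most $\exp(-t^2/4+Ca|u|^3)$. The integrand is at most $Cba(|u|^3+|t|^3)e^{-(b-1)t^2/4}$, so this range contributes at most $Ca\Lambda^3/\sqrt b$ to (11).
- For $1<|t|\le c_0/a$, both are at most $0.9$. The contribution is at most $C\sqrt b\,a^{-1}0.9^b$.
- For $|t|>c_0/a$, we use $|m|^b\le m(0)^b\le C$. The contribution is at most $C\sqrt b\,a^{-1}e^{-c_0^2\Lambda^2/2}$.

Thus (11) is $O(\eta)$, where $\eta=a\Lambda^3/\sqrt b\le a$. Chernoff's bound and $m(0)^b\le C$ give $\mathbb P(|V|>\Lambda\sqrt v)\le Ce^{-\Lambda^2/2}$. Therefore
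$$\mathbb P(\pm V>x\sqrt v)=(1+O(\eta))\,\mathbb P(Z>x),\qquad |x|\le\Lambda/2 .$$
The normal hazard rate is bounded below on $[-1,\infty)$. So the quantile coupling of $V$ with $Z$ satisfies $|V-\sqrt vZ|\le C\eta\sqrt v\le Ca\Lambda^3$ on $\{|Z|\le\Lambda/3\}$. Since $\|V\|_{2q}\le C\sqrt b$, the complement contributes at most $C\sqrt b\,e^{-c'\Lambda^2}\le a$ to the $L^q$ distance. $\square$

**Proof of Proposition 1.** (i) Let $I=[1,l]$. For $d\ge1$, replacing $\varepsilon_{1-d}$ changes $X(I)$ by at most $\Theta_d-\Theta_{d+l}$ in $L^q$. By (9),
$$\|X(I)-T_I\|_q^2\le C\sum_{d\le l}\Theta_d^2+Cl\Theta_l^2\le Cl^{2\kappa}.$$
In the sum in (4), the terms with $k<0$ vanish. By (9), the term $k=1$ is at most $C(\sum_{d\le l}\Theta_d^2)^{1/2}$, and a term with $k\ge2$ is at most $C\sqrt l\,(\Theta_{(k-1)l}-\Theta_{(k+1)l})$. Summation gives (4).

(ii) Let $G_I$ be the quantile transform of $T_I$, randomized by a spare uniform coordinate. Then $\|T_I-G_I\|_q=d_l:=\mathcal W(T_I,\mathcal N(0,l))$.

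By (i), $T_{[1,bl]}$ is within $Cbl^\kappa$ in $L^q$ of a sum of $b$ independent copies of $T_I$. Put $s_l=\|T_I\|_2$. The case $b=2$ gives $|s_{2l}-\sqrt2s_l|\le Cl^\kappa$. Since $s_l^2/l\to1$, iteration yields $|s_l-\sqrt l|\le Cl^\kappa$. For large $l$, let $T_1,T_2,\ldots$ be independent copies of $T_I/s_l$. Then $\|T_1\|_q\le C$ and
$$d_{bl}\le\sqrt l\,\mathcal W\Big(\sum_{i\le b}T_i,\mathcal N(0,b)\Big)+Cbl^\kappa,\qquad \mathcal W(T_1,\mathcal N(0,1))\le\frac{d_l+Cl^\kappa}{\sqrt l}. \tag{12}$$

Let $\omega=\max(\kappa,\limsup_l\log d_l/\log l)$. Given a small $\epsilon>0$, factor each large dyadic $L$ as $L=bl$ with $b\asymp L^\epsilon$. By (10) and (12),
$$\omega\le\max\{(1-\epsilon)/2+\epsilon/q,\ \kappa+\epsilon\}<1/2 .$$
Hence, for all small $\epsilon$ and all $\omega'$ slightly larger than $\omega$, Lemma 1 applies with $\rho=l^{\omega'-1/2}$ when $L$ is large. Inserting it in (12) and letting $\omega'\downarrow\omega$, we get
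$$\omega\le\max\{(1-\epsilon)\omega+\epsilon/q,\ \kappa+\epsilon\}.$$
Thus $\omega\le\max(1/q,\kappa+\epsilon)$, and so $\omega=\kappa$. $\square$

**Proof of Proposition 2.** Constants in this proof depend only on $q$ and $\beta$.

*Step 1: the filter.* Divide time into consecutive unit intervals, called stages and labeled $l=n,n/2,\ldots,l_0$. The last one ends at a time $t_*\le N+1$. During stage $l$ put
$$a_h(t)=N^{-4}l^{-1}(l/M_h)^\beta\mathbf 1_{M_h\ge l},\qquad A_h(t)=\int_0^ta_h\,ds,\qquad P_h(t)=|h|^{-2}+A_h(t),$$
where $|h|$ is the Euclidean norm. Then
$$A_h\le4a_h,\qquad P_h\ge a_h/2. \tag{13}$$
The first bound is a geometric sum. For the second, the preceding stage gives $A_h\ge a_h/2$ if $M_h\ge2l$, while $|h|^{-2}\ge a_h/2$ if $M_h=l$.

Let $W=(W_h)$ be a standard Brownian motion in $\mathbb R^n$, independent of $(\varepsilon,\varepsilon')$. Define
$$d\eta_h=\sqrt{a_h}\,\langle h,Y\rangle\,dt+dW_h,\qquad \eta_h(0)=0,\qquad \mathcal Y_t=\mathcal F_0\vee\sigma(\eta(s),s\le t).$$
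The innovation process, given by $d\nu_h=d\eta_h-\sqrt{a_h}\,\mathbb E(\langle h,Y\rangle\mid\mathcal Y_t)\,dt$, is a continuous $(\mathcal Y_t)$-martingale with the same quadratic covariation as $W$. So it is a standard $(\mathcal Y_t)$-Brownian motion; see [14, Chapter 7]. Put
$$L_h(t)=\frac1{P_h(t)}\int_0^t\sqrt{a_h}\,d\eta_h,\qquad u_h=\mathbb E(\langle h,Y\rangle\mid\mathcal Y_t)-L_h,\qquad w_t=\sum_hh\int_0^t\sqrt{a_h}\,dW_h .$$
Direct computation gives
$$\langle h,Y\rangle-L_h=\frac{\langle h,Y-w_t\rangle}{|h|^2P_h}, \tag{14}$$
$$dL_h=\frac{\sqrt{a_h}}{P_h}\,d\nu_h+\frac{a_h}{P_h}\,u_h\,dt. \tag{15}$$

*Step 2: the main estimate.* Fix $t$ in stage $l$ and $I\in\mathcal D_l$. Write $w=w_t$ and $v=\mathbb E(Y-w\mid\mathcal Y_t)$. We claim that
$$\big\|(|v(I)|-C\sqrt{l_0})_+\big\|_q\le Ce_l. \tag{16}$$

For $x,x'\in\mathbb R^n$ let $[x,x']=\sum_hA_h(t)\langle h,x\rangle\langle h,x'\rangle$. This is the covariance of $\langle x,w\rangle$ and $\langle x',w\rangle$. Write $[x]=[x,x]^{1/2}$. By (13) and (5),
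$$[x]\le2N^{-2}l^{-1/2}|x|_l,\qquad[\mathbf 1_I]\le CN^{-2}\sqrt l. \tag{17}$$
Let $\Phi$ be a bounded functional of $(\varepsilon_j)_{j\le0}$ and $(\eta(s))_{s\le t}$. Write $\Phi[x]$ for its value when the signal $Y$ is replaced by $x$ and $W$ is kept. It depends on $x$ only through the sums $x(I')$, $I'\in\mathcal D_l$. Set
$$\Gamma=G_I-w(I),\qquad D=R^I-R,\qquad D'=(G_I-G_I^I)\mathbf 1_I/l .$$
The vectors $Y+D$ and $Y^I+D'$ have the same block sums, namely $G_{I'}+R^I(I')$.

Condition on $\varepsilon_{I^c}$ and $\varepsilon'$. The observations of the signal $Y+D$ are then a fixed translate of the Gaussian process
$$W_h(s)+G_I\,\frac{h(I)}l\int_0^s\sqrt{a_h},\qquad s\le t.$$
Its covariances with $G_I$ and with $w(I)$ both equal $h(I)\int_0^s\sqrt{a_h}$. So it is independent of $\Gamma$, and
$$\mathbb E\,\Gamma\Phi[Y+D]=0. \tag{18}$$

Next let $\mathbb E_W$ denote integration over $W$ only. The Cameron–Martin formula gives
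$$\mathbb E_W\Gamma\Phi[x+x']=\mathbb E_W\Gamma_{x'}\Phi[x],\qquad\text{where }\ \Gamma_{x'}=(\Gamma+[\mathbf 1_I,x'])\,e^{\langle x',w\rangle-[x']^2/2}.$$
We apply this in (18), with $(x,x')=(Y,D)$ on the event $\mathcal G=\{[D]\le1/N\}$ and with $(x,x')=(Y^I,D')$ on its complement. Since $Y(I)-w(I)=R(I)+\Gamma$, we obtain
$$\mathbb E\,v(I)\Phi[Y]=\mathbb E\big\{(R(I)+\Gamma-\mathbf 1_{\mathcal G}\Gamma_D)\Phi[Y]\big\}-\mathbb E\big\{\mathbf 1_{\mathcal G^c}\Gamma_{D'}\Phi[Y^I]\big\}.$$

Let $\Omega_0$ be the event that $|G_I|,|G_I^I|,|w(I)|\le N\sqrt l$, that $|\langle D,w\rangle|\le N[D]$, and that $|\langle D',w\rangle|\le N[D']$. Then $\mathbb P(\Omega_0^c)\le Ce^{-N^2/2}$, and $[D']\le C/N$ on $\Omega_0$. We distinguish three cases.

- On $\Omega_0\cap\mathcal G$ we have $|\Gamma-\Gamma_D|\le CN^2\sqrt l\,[D]\le C|D|_l$, by (17).
- On $\Omega_0\cap\mathcal G^c$ we have $|\Gamma|+|\Gamma_{D'}|\le CN\sqrt l\le CN^2\sqrt l\,[D]\le C|D|_l$.
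- The variables $\Gamma$, $\mathbf 1_{\mathcal G}\Gamma_D$ and $\Gamma_{D'}$ have $L^{2q}$ norms at most $C\sqrt l$ for large $N$. For the last one, note that $[D']^2$ is at most $CN^{-4}$ times a squared standard normal variable. So their restrictions to $\Omega_0^c$ have $L^q$ norms at most $1$.

Since $\Phi[Y^I]$ has the same law as $\Phi[Y]$, assumption (6) gives
$$|\mathbb E\,v(I)\Phi[Y]|\le C\sqrt{l_0}\,\|\Phi[Y]\|_1+Ce_l\|\Phi[Y]\|_{q/(q-1)} .$$
As $v(I)\in L^q$, this extends by approximation to $\Phi[Y]=\operatorname{sgn}(v(I))(|v(I)|-C\sqrt{l_0})_+^{q-1}$. That choice proves (16).

*Step 3: the drift.* Let $M_h\ge l$. The support of $h$ contains $|h|^2/l$ intervals of $\mathcal D_l$. By (13) and (14), $|u_h|$ is at most $2N^4(M_h/l)^\beta$ times the average of $|v(I)|$ over these intervals. At most $n/M$ Haar vectors have $M_h=M$, and $\beta q\le1$. So (16) yields variables $\rho_h\ge0$ with
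$$|u_h|\le CN^4y+\rho_h,\qquad\sum_{h:M_h\ge l}\mathbb E\rho_h^q\le CN^{4q+1}\frac nl\,e_l^q. \tag{19}$$
Put $y'=N^5y$ and $\vartheta_h=u_h\mathbf 1\{|u_h|>y',\,M_h\ge l\}$. For large $N$ we have $|\vartheta_h|\le2\rho_h$. Since $|\vartheta_h|/y'$ is either zero or at least one,
$$\sum_h\mathbb E|\vartheta_h/y'|^j\le\sum_h\mathbb E|\vartheta_h/y'|^q\le\xi_l,\qquad j=1,2. \tag{20}$$

At time $t_*$, for $I\in\mathcal D_{l_0}$, the identity $Y(I)-w(I)=R(I)+\Gamma$ gives $\|(|Y(I)-w(I)|-2N\sqrt{l_0})_+\|_q\le2e_{l_0}$. The argument for (19) then shows that
$$\mathbb P\Big(\max_{M_h\ge l_0}|\langle h,Y\rangle-L_h(t_*)|>Cy'\Big)\le\xi_{l_0}\le\Xi. \tag{21}$$

*Step 4: change of measure.* Let $d\tilde\nu_h=d\nu_h+\sqrt{a_h}\,\vartheta_h\,dt$ during the stages $l>y^2$, and $d\tilde\nu_h=d\nu_h$ during the others. If an adapted drift $b$ is added to a Brownian motion, the resulting law has relative entropy at most $\frac12\mathbb E\int|b|^2dt$ with respect to Wiener measure [13, Proposition 1]. Here (20) gives
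$$\mathbb E\int|b|^2dt\le\sum_{l>y^2}N^{-4}l^{-1}y'^2\xi_l\le N^6\,\Xi .$$
Apply the entropy bound, Pinsker's inequality and a maximal coupling, all conditionally on $\mathcal F_0$. This produces a Brownian motion $\bar\nu$, independent of $\mathcal F_0$, with $\mathbb P(\bar\nu\ne\tilde\nu)\le N^3\sqrt\Xi$.

With further independent standard normal variables $\zeta_h$, define $Z$ by
$$\langle h,Z\rangle=\int_0^{t_*}\frac{\sqrt{a_h}}{P_h}\,d\bar\nu_h+\frac{\zeta_h}{\sqrt{P_h(t_*)}} .$$
These coefficients are independent with variances $1/P_h(0)=|h|^2$. So $Z$ is standard Gaussian and independent of $\mathcal F_0$.

Let $M_h\ge l_0$. By (13), $1/P_h(t_*)\le2N^4y^2$. Hence the terms involving $\zeta_h$ are all at most $y'$, outside an event of probability $1/n$. By (20) and Markov's inequality, the integral of $\sum_h|\vartheta_h|$ over the stages $l\le y^2$ is at most $y'$, outside an event of probability $\Xi$. Also $|u_h-\vartheta_h|\le y'$ whenever $a_h>0$, and $a_h/P_h\le2$.

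Combining these facts with (15) and (21), we get
$$\max_{M_h\ge l_0}|\langle h,Y-Z\rangle|\le CNy'$$
outside an event of probability $N^3\sqrt\Xi+2\Xi+1/n$. If $l_0\mid k$, then $\mathbf 1_{[1,k]}$ is a combination of at most $N+1$ Haar vectors with $M_h\ge l_0$, with coefficients of modulus at most one. This proves (7), which is trivial if $\Xi>1$. $\square$

We record two consequences.

First, if $G_I$ is taken from Proposition 1 and $Y(I)=X(I)$ for all $I\in\mathcal D_l$, then (4) and (5) show that (6) holds with
$$e_l=C_\epsilon l^{\kappa+\epsilon}. \tag{22}$$

Second, couplings of the kind given by Proposition 2 can be concatenated. Suppose that for every large $N$ we have such a vector $Z$, and that
$$\sum_N\mathbb P\Big(\max_{k\le n}\Big|\sum_{i\le k}(X_i-Z_i)\Big|>\lambda n^{1/r}\Big)<\infty\qquad\text{for all }\lambda>0. \tag{23}$$
Apply the $N$th construction to $(X_{n+1},\ldots,X_{2n})$, with fresh randomization. The resulting Gaussian vector is independent of $\mathcal F_n$ and the earlier randomizations jointly, hence of all earlier Gaussian vectors. Together these vectors form the increments of a Brownian motion. The Borel–Cantelli lemma and summation over blocks give (3).

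The logarithm in (8) comes from the following consequence of the tensorization of entropy. Put $p=q+1$ and $\psi(s)=\min(s^2,s^p)$.

**Lemma 2.** *Let $F$ be a real function of the innovations, let $A\subset\mathbb Z$ and $z>0$, and let $\Delta_j\ge|F-F^j|$ for $j\in A$. Put $\mathcal E=\{\mathbb P(F>z\mid\varepsilon_{A^c})>n^{-\beta}\}$. For $N\ge N_0(\beta)$,*
$$\mathbb P(F>2z,\ \mathcal E^c)\le C\,\mathbb E\psi\bigg(\frac{(\sum_{j\in A}\Delta_j^2)^{1/2}}{z\sqrt N}\bigg)+C\sum_{j\in A}\mathbb E\psi\Big(\frac{\Delta_j}z\Big)+Cn^{-3},$$
*where $C$ depends only on $q$ and $\beta$.*

**Proof.** We argue conditionally on $\varepsilon_{A^c}$, on the event $\mathcal E^c$. Let $u=\min\{1,(F/z-1)_+\}$ and $f=u^p+n^{-3}$, and write $\operatorname{Ent}f=\mathbb Ef\log(f/\mathbb Ef)$.

For $\phi=\beta\log n\cdot\mathbf 1_{u>0}$ we have $\mathbb Ee^\phi\le2$. By entropy duality,
$$\operatorname{Ent}f\ge\mathbb Ef\phi-\mathbb Ef\,\log\mathbb Ee^\phi\ge cN\,\mathbb Eu^p-n^{-3}.$$
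Tensorization [4, Theorem 4.10] and Jensen's inequality give
$$\operatorname{Ent}f\le\frac12\sum_{j\in A}\mathbb E(f-f^j)(\log f-\log f^j).$$
The extension to infinite $A$ follows by martingale convergence.

For $0\le s\le t\le1$,
$$(t^p-s^p)\log\frac{t^p+n^{-3}}{s^p+n^{-3}}\le Cs^{p-2}(t-s)^2+CN(t-s)^p .$$
The first term suffices when $s\ge t/2$, and the second when $s<t/2$. Since $|u-u^j|\le\min(1,\Delta_j/z)$, we obtain
$$\mathbb Eu^p\le C_1\mathbb Eu^{p-2}Q^2+C\sum_j\mathbb E\psi(\Delta_j/z)+Cn^{-3},\qquad Q=\frac{(\sum_j\Delta_j^2)^{1/2}}{z\sqrt N}.$$
Either $C_1Q^2\le u^2/2$ or $u\le\min(1,\sqrt{2C_1}\,Q)$. Hence $C_1u^{p-2}Q^2\le u^p/2+C\psi(Q)$. Finally, $u=1$ on $\{F>2z\}$. $\square$

**Proof of Theorem 1(i).** By (8) and monotonicity, $\Theta_l\le Cl^{1/q-1/2}\sqrt{\log l}$ for $l\ge2$. So Proposition 1 holds for every $\kappa\in(1/q,1/2)$. Below, factors $n^{o(1)}$ are uniform over the intervals concerned. Put
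$$\tau=n^{1/q},\qquad y=\tau N^{-9},\qquad\beta=\frac{q-2}{5q^2},$$
and choose dyadic $l_0\asymp\tau^2n^{-3\beta}$ and $m\asymp\tau^2n^\beta$. For large $N$,
$$y\ge n^\beta\sqrt{l_0},\qquad(m/l_0)\,l_0^{2/q}\le l_0n^{-\beta},\qquad n^{2\beta}m\le n^{1-c}. \tag{24}$$
With $G_K$ from Proposition 1, let $U_i=G_K/l_0$ for $i\in K\in\mathcal D_{l_0}$, and let $V=X-U$.

*Step 1: rough bounds for $V$.* For $I\in\mathcal D_l$ and dyadic $k_0\le l$,
$$X(I)=(X(I)-T_I)+\sum_{\substack{k_0<k\le l\\k\text{ dyadic}}}\ \sum_{J\in\mathcal D_k,\,J\subset I}(T_J-T_{J'}-T_{J''})+\sum_{K\in\mathcal D_{k_0},\,K\subset I}T_K,$$
where $J',J''$ are the halves of $J$.

If $l_0\le l\le m$, take $k_0=l_0$ and replace $T_K$ by $T_K-G_K$ to obtain $V(I)$. The first term has $L^q$ norm at most $l^{1/q}n^{o(1)}$. For each $k\ge l_0$, the sum at level $k$ has $l/k$ independent centered terms of norm at most $k^{1/q}n^{o(1)}$. By (10) and (24), it is within $l^{1/q}n^{o(1)}$ in $L^q$ of a centered Gaussian variable of variance at most $l_0n^{-\beta+o(1)}$. There are at most $N+1$ levels, so
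$$\big\|(|V(I)|-\sqrt{l_0}/N)_+\big\|_q\le l^{1/q}n^{o(1)},\qquad l_0\le l\le m. \tag{25}$$

If $l<l_0$, take $k_0=1$. The Gaussian variables now have variance at most $l_0n^{o(1)}$, and so does $U(I)$. Hence (25) holds with $\tau N^{-3}$ in place of $\sqrt{l_0}/N$.

In both cases $\mathbb P(|V(I)|>\tau N^{-2})\le ln^{-1+o(1)}$. Every interval is a disjoint union of at most $2N$ dyadic intervals. So for fixed $\lambda>0$ and every dyadic interval $B$ with $|B|\le m$,
$$\mathbb P(\operatorname{osc}_BV>\lambda\tau)\le|B|\,n^{-1+o(1)}. \tag{26}$$

*Step 2: the coupling.* Let $\bar V$ be obtained by averaging $V$ over each $H\in\mathcal D_m$. We apply Proposition 2 to $Y=U+\bar V$.

For $l\ge m$, the block sums of $Y$ and $X$ agree. So (22) allows $e_l=l^{1/q}n^{o(1)}$.

For $l_0\le l<m$, use $U(I)$ as the Gaussian variable attached to $I$. Then $R=\bar V$. If $I\subset H\in\mathcal D_m$, then (5) gives
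$$|R(I)|+|R-R^I|_l\le\frac lm|V(H)|+C\Big(\frac lm\Big)^{\beta/2}\Big(|V(I)|+|V(I)^I|+\sum_{I'\in\mathcal D_l,\,I'\ne I}|X(I')-X(I')^I|\Big).$$
By (4) and (25), we may take $e_l=(l/m)^{\beta/2}l^{1/q}n^{o(1)}$.

Since $\beta q/2\le1$, it follows that
$$\Xi\le n^{o(1)}\sum_l\min(1,l/m)^{\beta q/2}\min(1,y^2/l)\le n^{o(1)}(y^2/m)^{\beta q/2}\le n^{-c}.$$
The probabilities in (7) are therefore summable in $N$, and $N^8y=o(\tau)$.

The vector $X-Y=V-\bar V$ sums to zero on each $H\in\mathcal D_m$. So the maximum in (23) exceeds the maximum in (7) by at most
$$3\max_{H\in\mathcal D_m}\operatorname{osc}_HV+\max_{K\in\mathcal D_{l_0}}(|G_K|+\operatorname{osc}_KZ).$$
The second term exceeds $N\sqrt{l_0}=o(\tau)$ with summable probability. It remains to prove that, for every $\lambda>0$ and $z=\lambda\tau$,
$$\sum_N\mathbb P\Big(\max_{H\in\mathcal D_m}\operatorname{osc}_HV>24z\Big)<\infty. \tag{27}$$

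*Step 3: a large oscillation contains two separated ones.* Let $B\subset H\in\mathcal D_m$ be a dyadic interval of length $l\ge2$. Put
$$B^*=(B-l)\cup B,\qquad B^+=B^*\cup(B+l).$$
At most two $K\in\mathcal D_{l_0}$ meet both $B^*$ and its complement. Let $\tilde V$ be $V$ with the corresponding $G_K$ set to zero. Let $F_1=\operatorname{osc}_B\tilde V$, and let $F_2$ be the largest oscillation of $\tilde V$ on a component of $H\setminus B^+$. If this set is empty, put $F_2=0$.

Let $\Omega_1=\{\max_{i\le n}|X_i|\le z,\ \max_K|G_K|\le z/4\}$. Then $\sum_N\mathbb P(\Omega_1^c)<\infty$, by $X_0\in L^q$ and Gaussian tail bounds.

Suppose that $\Omega_1$ occurs and $\operatorname{osc}_HV>24z$. Take a shortest dyadic $B\subset H$ with $\operatorname{osc}_BV>3z$. Then $|B|\ge2$. By minimality, each dyadic subinterval of $H$ of length $|B|$ has oscillation at most $6z$. So $\operatorname{osc}_{B^+\cap H}V\le18z$, and some component of $H\setminus B^+$ has oscillation greater than $3z$. Passing to $\tilde V$ changes oscillations by at most $z/2$. Thus $F_1>2z$ and $F_2>2z$.

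To prove (27) it therefore suffices to show that
$$\sum_N\ \sum_{B:\,2\le|B|\le m}\mathbb P(F_1>2z,\ F_2>2z)<\infty. \tag{28}$$

*Step 4: decoupling.* Define
$$\Delta_j=\sum_{i\in B}|X_i-X_i^j|\quad(j\notin B^*),\qquad\Delta_j=\sum_{i>j+l}|X_i-X_i^j|\quad(j\in B^*).$$
By causality and the definition of $\tilde V$, we have $|F_1-F_1^j|\le\Delta_j$ for $j\notin B^*$, and $|F_2-F_2^j|\le\Delta_j$ for $j\in B^*$. Up to a shift of the index, the law of $(\Delta_j)$ depends only on $l$. Moreover $\|\Delta_j\|_q\le\Theta_l$ and $\sum_j\|\Delta_j\|_q\le3l\Theta_l$. Hence
$$\mathbb E\Big(\sum_j\Delta_j^2\Big)^{q/2}\le(3l)^{q/2}\Theta_l^q,\qquad\sum_j\mathbb E\Delta_j^q\le3l\Theta_l^q. \tag{29}$$

Apply Lemma 2 to $F_1$ with $A=\mathbb Z\setminus B^*$, and to $F_2$ with $A=B^*$. The exceptional events $\mathcal E_1$ and $\mathcal E_2$ depend on disjoint sets of innovations, so they are independent. By Markov's inequality, (26) and the Gaussian tails of the $G_K$,
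$$\mathbb P(\mathcal E_1\cap\mathcal E_2)\le n^{2\beta}\,\mathbb P(F_1>z)\,\mathbb P(F_2>z)\le lm\,n^{2\beta-2+o(1)}.$$
The sum over $B$ is at most $mn^{2\beta-1+o(1)}$, which is summable in $N$ by (24). The terms $Cn^{-3}$ of Lemma 2 also have a finite sum.

For the other terms of Lemma 2, fix $l=2^k$. There are $2^N/l$ intervals $B$ of this length, and $N\ge k$. Since $2<q<p$,
$$\sum_N2^N\psi(s2^{-N/q})\le Cs^q,\qquad s\ge0 .$$
Replace $\sqrt N$ by $\sqrt k$, sum over $N$, and use (29). The remaining contribution to (28) is at most
$$C\lambda^{-q}\sum_{l=2^k,\ k\ge1}\big(l^{q/2-1}k^{-q/2}+1\big)\Theta_l^q .$$
This is finite by (8) and the monotonicity of $\Theta_l$. So (23) holds with $r=q$. $\square$

**Proof of Theorem 2(i).** Lowering $q$ does not increase $\Theta_n$, so we may assume $r<q\le r+2$. Then $\chi_c=(r-2)/(2q)<1/2-1/q$, and we may also assume $\chi\le1/2-1/q$.

Apply Proposition 2 with $Y=X$, $l_0=1$, $\beta=1/q$ and $y=n^{1/r}N^{-9}$. By (22), we may take $e_l=Cl^{1/2-\chi_c-\epsilon}$ for some $0<\epsilon\le(q-r)/(2q)$. Then
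$$\xi_l=CN^{9r}(l/y^2)^{(q-r)/2}\,l^{-q\epsilon}.$$
Since $q\epsilon\le(q-r)/2\le1$, every term of $\Xi$ is at most $CN^{9r}y^{-2q\epsilon}$. Hence $\Xi\le n^{-c}$ for large $N$, and (7) gives (23). $\square$

The nonlinear counterexamples use bursts triggered by moderate deviations of a moving sum. Jirak [9] uses thresholded moving averages of a similar kind to obstruct relative tail estimates.

**Lemma 3.** *Let $0<a<a'$, $r>2$ and $\epsilon>0$. For all large dyadic $k$ there are $\pi_k\in[k^{-a'},k^{-a}]$ with the following property. Let $\mathcal K$ be a set of such $k$. For $k\in\mathcal K$, let $b_k$ be an integer with $1\le b_k\le2/\pi_k$, and let*
$$x_k\ge\max\{(3kb_k)^{1/r},k^{1/2+\epsilon}\},\qquad d_k=x_k\pi_k^{1/q}\sqrt{k^{-1}\log k}.$$
*If $\sum_{\mathcal K}d_k<\infty$ and $\sum_{\mathcal K}b_k\pi_k=\infty$, then there is a process (1) with $\sigma\ge1$ and*
$$\Theta_n\le C\sum_{k\in\mathcal K,\ 2k>n}d_k,\qquad n\ge1,$$
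*for which (3) fails under every coupling.*

**Proof.** Let $\varepsilon_i=(s_{i,k})_{k\ge0}$ consist of independent symmetric signs. For fixed $k$ put
$$Z_i=k^{-1/2}\sum_{0\le j<k}s_{i-j,k},\qquad M_i=\max_{0\le j<k}Z_{i-j}.$$
For each fixed $u>0$ we have $\mathbb P(M_0>\sqrt{2u\log k})=k^{-u+o(1)}$. The lower bound follows from moderate deviations of the binomial law. For the upper bound, use a grid of mesh $\lfloor k/\log^2k\rfloor$ and Hoeffding's maximal inequality between grid points. For $t\ge1$ this gives
$$\mathbb P(M_0>t)\le C\log^2k\,\big(e^{-(t-1)^2/2}+e^{-c\log^2k}\big).$$

Take $a<u_1<u_2<a'$, and cut $[\sqrt{2u_1\log k},\sqrt{2u_2\log k}]$ into $\lceil\log k\rceil$ equal parts. By the pigeonhole principle, one part $[t,t']$ satisfies $\mathbb P(M_0>t)\le e^{a'}\mathbb P(M_0>t')$. Define
$$\pi_k=\mathbb P(M_0>t'),\qquad V_{i,k}=\min\Big\{1,\frac{(M_i-t)_+}{t'-t}\Big\}.$$
Changing one sign moves $M_i$ by at most $2/\sqrt k$. It therefore moves $V_{i,k}$ by at most $C\sqrt{k^{-1}\log k}$, and only on an event of probability at most $C\pi_k$. Also, $V_{i,k}$ depends only on lags below $2k$, and $\|V_{i,k}\|_q\le C\pi_k^{1/q}$. Hence
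$$X_i=s_{i,0}+\sum_{k\in\mathcal K}\frac{x_k}k(V_{i,k}-\mathbb EV_{i,k})$$
converges in $L^q$ and satisfies the stated bound on $\Theta_n$. Its components are independent, so $\sigma\ge1$.

Let $n_k=3kb_k$. The events $\{M_{2kj}>t'\}$, $1\le j\le b_k$, are independent. Each of them produces an interval of length $k$ in $[1,n_k]$ on which $V_{i,k}=1$. By the second Borel–Cantelli lemma, almost surely such an interval exists for infinitely many $k$. When it does, let $J_k$ be the first one.

The other components of $X$ are independent of $J_k$, and their sum over a fixed interval of length $k$ has variance at most $Ck$. So their sum over $J_k$ is below $-x_k/2$ with probability at most $Ck^{-2\epsilon}$. This is summable over dyadic $k$. Therefore $X(J_k)\ge x_k/3$ infinitely often, almost surely.

On the other hand, $n_k\le k^C$. So almost surely the increments of $\sigma\mathbb B$ over intervals of length $k$ in $[0,n_k]$ are $O(\sqrt{k\log k})=o(x_k)$. Under any coupling it follows that
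$$\max_{i\le n_k}|S_i-\sigma\mathbb B(i)|\ge x_k/12\ge n_k^{1/r}/12$$
infinitely often. $\square$

**Proof of Theorem 1(ii).** We may assume $\theta_n\to0$. Otherwise replace $\theta_n$ by $n^{-\chi}$ with $0<\chi<1/2-1/q$. For dyadic $k\ge2$ put
$$c_k=k^{1/2-1/q}(\log k)^{-1/2},\qquad t_k=\theta_{2k}-\theta_{4k}.$$
By assumption, $\sum_k(c_k\theta_{2k})^q=\infty$. Also
$$c_k\theta_{2k}\le C\sum_{j\ge0}2^{-cj}c_{2^jk}\,t_{2^jk}.$$
By Young's inequality, $\sum_k(c_kt_k)^q=\infty$.

Let $\gamma_k=\min\{1,(c_kt_k)^q\}$, and let $\mathcal K$ consist of the large dyadic $k$ with $\gamma_k\ge1/k$. Then $\sum_{\mathcal K}\gamma_k=\infty$. Apply Lemma 3 with $r=q$, $a=q+1$, $a'=q+2$, $\epsilon=1/2$ and
$$b_k=\lceil\gamma_k/\pi_k\rceil,\qquad x_k=(3kb_k)^{1/q}\ge k.$$
Here $b_k\pi_k\ge\gamma_k$ and $d_k\le C\gamma_k^{1/q}/c_k\le Ct_k$. The bound on $\Theta_n$ telescopes to $\Theta_n\le C\theta_n$. $\square$

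**Proof of Theorem 2(ii).** Suppose first that $q<r+2$, so that $q\chi<r/2-1$. Choose $q\chi<a<a'<r/2-1$ and $0<\epsilon<a/q-\chi$. Apply Lemma 3 to all large dyadic $k$, with $b_k=\lceil1/\pi_k\rceil$ and $x_k=k^{1/2+\epsilon}$. We have $3kb_k\le k^{r/2}$ and $d_k\le k^{-\chi}$, as required.

Now let $q\ge r+2$, so that $\chi\le(r-2)/(2r+4)$. Take standard normal innovations and
$$X_i=\sum_{j\ge0}(j+1)^{-1-\chi}\varepsilon_{i-j}.$$
Then $\Theta_n=O(n^{-\chi})$, and $\sigma$ is the sum of the coefficients. Since $\mathbb EX_0X_j\ge(j+1)^{-1-\chi}$,
$$m\sigma^2-\mathbb ES_m^2=2\sum_{j\ge1}\min(j,m)\,\mathbb EX_0X_j\ge cm^{1-\chi}.$$

Split $[1,bm]$ into $b$ intervals $I$ of length $m$, and let $Q(x)=(\sum_Ix(I)^2)^{1/2}$. Let $Z$ be the sequence of unit increments of $\mathbb B$. Both $Q(X)$ and $Q(\sigma Z)$ are $\sigma\sqrt m$-Lipschitz functions of independent standard normal variables. By the Gaussian Poincaré inequality, their variances are at most $\sigma^2m$. Their second moments are $b\,\mathbb ES_m^2$ and $bm\sigma^2$.

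By Chebyshev's inequality, under any coupling the following holds with probability at least $1/2$:
$$2\sqrt b\max_{i\le bm}|S_i-\sigma\mathbb B(i)|\ge Q(\sigma Z)-Q(X)\ge c\sqrt b\,m^{1/2-\chi}-5\sigma\sqrt m .$$
Take $b=\lceil Lm^{2\chi}\rceil$ with $L$ a large constant, and put $n=bm$. Then, with probability at least $1/2$,
$$\max_{i\le n}|S_i-\sigma\mathbb B(i)|\ge cm^{1/2-\chi}\ge c'n^{(1-2\chi)/(2+4\chi)}\ge c'n^{1/r}.$$
Since $m$ is arbitrary, (3) fails. $\square$
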